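\documentclass{amsart}

\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}

\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}

\numberwithin{equation}{section}

\title[Full dimension of chaos near invariant tori]{Full dimension of chaos for symplectomorphisms with invariant tori}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{document}

\begin{abstract}
We consider the union of all horseshoes of a smooth symplectomorphism of a closed manifold of arbitrary dimension. We prove that in a $C^\infty$ generic family with finitely many parameters, for every value of the parameter, this set has full Hausdorff dimension in each neighborhood of each homologically trivial KAM torus. In particular, for a generic map it has full dimension near every totally elliptic periodic point. We also show that the horseshoes of a generic Hamiltonian flow with at least two degrees of freedom form a set of full dimension.
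\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

The Hausdorff dimension of horseshoes was used by Newhouse in \cite{Ne} to measure the chaotic part of a conservative system. For a symplectomorphism $f$ of a manifold $M$ we consider the set
\[
\mathcal S_f=\bigcup\{\Lambda : \Lambda \text{ is a horseshoe of } f\}.
\]
KAM theory shows that quasi-periodic motions occupy positive volume near a generic elliptic periodic point. Chaotic motions are expected to occupy a comparable part of the space between the invariant tori. In terms of dimension, one asks whether a typical map with invariant tori satisfies $\dim_H\mathcal S_f=\dim M$.

On surfaces much is known. Newhouse \cite{Ne} studied the question in the $C^1$ topology, where invariant circles do not persist. Duarte \cite{Du1} constructed horseshoes of the standard map whose dimension tends to two as the coupling tends to infinity. Gorodetski \cite{Go} proved that for a residual set of large couplings, the standard map has an increasing sequence of horseshoes whose dimensions tend to two. Gelfreich and Turaev \cite{GT} showed that the dynamics near an elliptic point of a generic area-preserving map is universal, which also produces such large horseshoes. These last two results rely on the theory of homoclinic tangencies on surfaces. Other related works include \cite{BCF}, on large horseshoes in any dimension in the $C^1$ topology, and \cite{BT,BCI}, where positive metric entropy is created by special smooth perturbations.

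The aim of this paper is to answer the question in every dimension and in the $C^\infty$ topology (see Theorem A). Typicality is understood in a strong sense: in a generic family with any finite number of parameters, there is no exceptional parameter at all. As far as we know, for $\dim M\geq4$ the result is new even for a single generic map, and the statement about all parameters is new even on surfaces.

We do not use homoclinic tangencies. We first show that the linear shear is a limit of maps with horseshoes of nearly full dimension (Theorem B). The construction uses the classical separatrix map, see \cite{TZ}, and the anti-integrable limit of Aubry and Abramovici \cite{AA}. The principle that a saddle with multiplier close to one and a very small splitting generates a large horseshoe comes from \cite{Du2,Go}. We then insert an exact shear next to an invariant torus. Making a map integrable near a torus by cutting off its normal form goes back at least to Douady \cite{Do}. The use of persistent KAM circles to treat all parameters of a family at once is due to Asaoka \cite{As}, who studied the growth of periodic points. See also \cite{BB} for an application of KAM circles to emergence.

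\subsection{Structure of the paper}
Section \ref{sec:setting} contains the definitions and the statements of Theorems A and B. Theorem B is proved in Section \ref{sec:B}. Sections \ref{sec:tori} and \ref{sec:dim} are devoted to Theorem A and the corollaries.

\section{The setting and the main results}\label{sec:setting}

Let $(M,\omega)$ be a closed symplectic manifold of dimension $2n\geq2$. All maps are of class $C^\infty$. A \emph{horseshoe} is a compact invariant hyperbolic set on which the map is conjugate to a transitive subshift of finite type with positive entropy.

Fix an integer $k\geq0$ and put $P=[0,1]^k$. Let $\mathcal F$ be the space of smooth maps $P\times M\to M$, $(a,z)\mapsto f_a(z)$, such that each $f_a$ is a symplectomorphism. With the $C^\infty$ topology, $\mathcal F$ is a second countable Baire space. For $k=0$ it is the symplectomorphism group of $M$.

Let $f$ be a symplectomorphism. Consider an embedded Lagrangian torus $\mathcal T$ such that $f^p(\mathcal T)=\mathcal T$ and the sets $\mathcal T,\ldots,f^{p-1}(\mathcal T)$ are disjoint. We call it a \emph{KAM torus} if it satisfies the following conditions.

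\begin{enumerate}
\item[\textbf{A1.}] The map $f^p|_{\mathcal T}$ is smoothly conjugate to the translation of $\mathbb T^n=\mathbb R^n/\mathbb Z^n$ by a Diophantine vector $\alpha$. That is, for some $\gamma,\nu>0$ we have $\operatorname{dist}(j\cdot\alpha,\mathbb Z)\geq\gamma|j|^{-\nu}$ for all $j\in\mathbb Z^n\setminus\{0\}$.
\item[\textbf{A2.}] Extend this conjugacy to symplectic coordinates $(\theta,I)\in\mathbb T^n\times\mathbb R^n$ near $\mathcal T=\{I=0\}$, and write
\[
f^p(\theta,I)=\big(\theta+\alpha+B(\theta)I+O(|I|^2),\ I+O(|I|^2)\big).
\]
Then the matrix $\int B(\theta)\,d\theta$ is invertible.
\item[\textbf{A3.}] The map $H_1(\mathcal T;\mathbb R)\to H_1(M;\mathbb R)$ vanishes.
\end{enumerate}

Condition \textbf{A3} holds whenever $\mathcal T$ lies in a ball. It implies that a small symplectic perturbation has zero flux across each loop in $\mathcal T$. Hence, for $g$ close to $f$, the map $g^p$ is exact symplectic in the coordinates $(\theta,I)$. The smooth KAM theorem for exact symplectic maps then gives the following, see \cite{Bo}.

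\begin{thm}\label{thm:KAM}
Let $\mathcal T$ be a KAM torus of $f$. Every symplectomorphism $g$ sufficiently $C^\infty$ close to $f$ has a KAM torus $\mathcal T_g$ with the same $p$ and $\alpha$, where $\mathcal T_f=\mathcal T$. The embedding $\mathbb T^n\to\mathcal T_g$ conjugating the translation to $g^p$ can be chosen to depend continuously on $g$, and smoothly on the parameter in smooth families.
\end{thm}

Our main result is as follows.

\begin{thmA}
For every $n\geq1$ and $k\geq0$ there is a residual set $\mathcal R\subset\mathcal F$ with the following property. If $(f_a)\in\mathcal R$, then for every $a\in P$, every KAM torus $\mathcal T$ of $f_a$, and every neighborhood $U$ of $\mathcal T$,
\[
\dim_H(\mathcal S_{f_a}\cap U)=\dim M.
\]
More precisely, every neighborhood of the orbit of $\mathcal T$ contains horseshoes of $f_a$ with Hausdorff dimension arbitrarily close to $2n$.
\end{thmA}

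A periodic point is \emph{totally elliptic} if its multipliers are distinct, non-real, and of modulus one. We call it \emph{non-degenerate} if it has no resonances of order at most four and the twist matrix of its Birkhoff normal form is invertible.

\begin{cor}\label{cor:elliptic}
Let $(f_a)\in\mathcal R$ and $a\in P$. Then $\mathcal S_{f_a}$ has full Hausdorff dimension in every neighborhood of every non-degenerate totally elliptic periodic point of $f_a$. For a $C^\infty$ generic symplectomorphism, this holds at all totally elliptic periodic points.
\end{cor}

For flows the construction needs no hypothesis on the dynamics. Given $H\in C^\infty(M)$, let $\mathcal S_H$ be the union of the orbits of its Hamiltonian flow that pass through a horseshoe of some Poincar\'e map in an energy level.

\begin{cor}\label{cor:flows}
If $\dim M\geq4$, then $\dim_H\mathcal S_H=\dim M$ for a residual set of $H\in C^\infty(M)$.
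\end{cor}

Our horseshoes need not be conformal, so we control their dimension through invariant measures. Let $\mu$ be an ergodic measure on a horseshoe, with distinct positive Lyapunov exponents $\chi_1<\dots<\chi_l$ of multiplicities $n_1,\ldots,n_l$. Put
\begin{equation}\label{eqn:defect}
\Delta(\mu)=\frac1{\chi_1}\Big(\sum_{i=1}^l n_i\chi_i-h_\mu(f)\Big).
\end{equation}
A horseshoe is \emph{$\delta$-full} if it carries an ergodic measure with $\Delta(\mu)<\delta$. We show in Section \ref{sec:dim} that this property is open, and that it forces the dimension to exceed $2n-2\delta$.

For a diagonal matrix $E$ with diagonal entries $e_i=\pm1$, let
\[
S_E(x,u)=(x+Eu,u),\qquad (x,u)\in\mathbb R^n\times\mathbb R^n .
\]

\begin{thmB}
For every $E$, every $\delta>0$, and every neighborhood $W$ of the origin in $\mathbb R^{2n}$, there is a sequence of symplectomorphisms $F_N$ of $\mathbb R^{2n}$ such that:
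\begin{enumerate}
\item $F_N\to S_E$ with all derivatives, uniformly on compact sets;
\item each $F_N$ has a $\delta$-full horseshoe contained in $W$.
\end{enumerate}
\end{thmB}

\begin{remark}
Genericity cannot be dropped from Theorem A. By Lemma \ref{lem:integrable}, any given KAM torus acquires a neighborhood free of horseshoes after a small perturbation. We also point out what is not proved here. We do not obtain a chaotic set of positive volume. In contrast with \cite{Go}, we do not show that the horseshoes lie in one transitive set, and our perturbations are not analytic.
\end{remark}

\section{Proof of Theorem B}\label{sec:B}

\subsection{Summary of the proof}
We start in the plane, with the time-$\tau$ map of a Hamiltonian flow having a homoclinic loop. After a linear change of coordinates, this map tends to the shear as $\tau\to0$.

We then split the loop by a perturbation of size $\eta$. Orbits whose energy is of order $\eta$ return with an expansion of order $1/\tau$, however small $\eta$ is. In Lemma \ref{lem:shift} we find a full shift, with a number of symbols also of order $1/\tau$, among these returns. Its entropy is therefore almost equal to its Lyapunov exponent. Finally we take a product of $n$ copies.

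\subsection{The return map}
Fix $w>0$ with $[-w,w]^{2n}\subset W$, and fix $x_*\in(0,w)$. Choose a small $c>0$ and a compactly supported smooth function $V$ on $\mathbb R$ such that
\[
V(x)=-x^2/2 \ \text{ for } |x|\leq2c,\qquad V<0 \text{ on }(0,x_*),\qquad V(x_*)=0<V'(x_*).
\]
Let $\Phi^t$ be the flow of $\dot x=v$, $\dot v=-V'(x)$. It preserves the energy $v^2/2+V(x)$, and the origin is a saddle with a homoclinic loop over $[0,x_*]$. For small $y>0$ there is a closed orbit of energy $-y$ just inside the loop. Denote its period by $T(y)$.

\begin{lem}\label{lem:period}
We have $T(y)=-\log y+b(y)$, where $b$ extends smoothly to a neighborhood of $0$.
\end{lem}

\begin{proof}
In the region $x\leq c$ the orbit is given by $x=\sqrt{2y}\cosh t$. The time it spends there is
\[
2\log\big(c+\sqrt{c^2-2y}\,\big)-\log(2y).
\]
The rest of the period is the transition time between two transversals along a compact arc of the loop. It is smooth near $y=0$.
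\end{proof}

For small $t_0,y_0>0$, the map $(t,y)\mapsto\Phi^t\big(c,\sqrt{c^2-2y}\big)$ defines coordinates on a box $[0,t_0]\times[-y_0,y_0]$. In them the energy is $-y$ and the area form is $\pm\,dt\wedge dy$.

Take large integers $N$ and $L$, with $L$ chosen after $N$, and put
\[
\tau=\frac1{10N}<t_0,\qquad \eta=\exp\big(b(0)-L\tau\big).
\]
Choose a Hamiltonian that is independent of $L$, is compactly supported in $(0,\tau)\times(-y_0,y_0)$, and equals $\pm\frac\tau2(t/\tau-\frac12)^2$ near the set where $t/\tau\in[\frac14,\frac34]$ and $|y|\leq y_0/2$. Let $\kappa$ be its time-$\eta$ map. For the appropriate sign and large $L$,
\[
\kappa(t,y)=\big(t,\ y+\eta(t/\tau-\tfrac12)\big)\qquad\text{if } t/\tau\in[\tfrac14,\tfrac34],\ |y|\leq y_0/4 .
\]
For fixed $N$, the map $\kappa$ tends to the identity in $C^\infty$ as $L\to\infty$.

Set $G=\Phi^\tau\circ\kappa$. Let $R$ be the first return map of $G$ to the strip $\{0\leq t<\tau,\ 0<y<y_0\}$, written in the variables $s=t/\tau$ and $z=y/\eta$.

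Suppose that $s\in[\frac14,\frac34]$ and $z\in(\frac12,2)$. The map $\kappa$ moves the point to the closed orbit of energy $-\eta z'$, where $z'=z+s-\frac12>0$. The point then advances along this orbit by time $\tau$ per iterate, and does not meet the support of $\kappa$ before returning to the strip. If the return takes $\ell$ iterates, then the new value of $s$ is $s+\ell-T(\eta z')/\tau$. By Lemma \ref{lem:period},
\[
\frac{T(\eta z')}{\tau}=L-\frac{\varphi(z')}{\tau},\qquad\text{where }\ \varphi(z)=\log z+b(0)-b(\eta z).
\]
Thus $R(s,z)=(s',z')$, where
\begin{equation}\label{eqn:return}
z'=z+s-\tfrac12,\qquad s'=s+\frac{\varphi(z')}{\tau}-m .
\end{equation}
Here $m$ is the integer for which $s'\in[0,1)$, and the return time is $L-m$.

\subsection{The horseshoe}
Let $J=[1,\frac98]$. As $L\to\infty$, the function $\varphi$ converges to $\log$ in $C^1(J)$. For $N\geq3$ we have $(N+\frac14)\tau<0.11<\log\frac98$. So for all large $L$,
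\begin{equation}\label{eqn:phi}
\tfrac45\leq\varphi'\leq\tfrac{11}{10}\ \text{ on } J,\qquad \varphi(J)\supset\big[\tfrac34\tau,\ (N+\tfrac14)\tau\big].
\end{equation}

\begin{lem}\label{lem:shift}
For $N\geq3$ and large $L$, the map $R$ has a compact invariant set $\Lambda_0$ such that:
\begin{enumerate}
\item $R|_{\Lambda_0}$ is conjugate to the full shift on the symbols $m\in\{1,\ldots,N\}$, and the symbol $m$ corresponds to the return time $L-m$;
\item $\Lambda_0$ is hyperbolic, and its positive Lyapunov exponents are at most $\log(12N)$.
\end{enumerate}
\end{lem}

\begin{proof}
Given $\mathbf m=(m_j)\in\{1,\ldots,N\}^{\mathbb Z}$, consider the following operator on $J^{\mathbb Z}$:
\[
(z_j)\longmapsto\Big(\varphi^{-1}\big(\tau(m_j+z_{j+1}-2z_j+z_{j-1})\big)\Big).
\]
Since $|z_{j+1}-2z_j+z_{j-1}|\leq\frac14$, it is well defined by (\ref{eqn:phi}). Its Lipschitz constant in the supremum norm is at most $5\tau<1$. Let $(z_j)$ be its fixed point, and put $s_j=\frac12+z_{j+1}-z_j$. Then $s_j\in[\frac38,\frac58]$ and
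\[
s_{j+1}-s_j=z_{j+2}-2z_{j+1}+z_j=\frac{\varphi(z_{j+1})}\tau-m_{j+1}.
\]
Comparing with (\ref{eqn:return}), we get $R(s_j,z_j)=(s_{j+1},z_{j+1})$, with return time $L-m_{j+1}$.

The fixed point is the uniform limit of the iterates of a constant sequence, and each coordinate of each iterate depends on finitely many $m_j$. Hence the map $\mathbf m\mapsto(s_0,z_0)$ is continuous. It is injective, because the return times along the orbit determine $\mathbf m$. Its image $\Lambda_0$ satisfies Statement (1).

Near $\Lambda_0$ we use the coordinates $(z,z')$. At the point $(z_j,z_{j+1})$,
\[
DR=\begin{pmatrix}0&1\\-1&A\end{pmatrix},\qquad A=2+\frac{\varphi'(z_{j+1})}{\tau}\in[8N,\,12N-1].
\]
This matrix maps the cone $|\xi_1|\leq|\xi_2|$ strictly into itself. It multiplies the maximum norm of each vector in that cone by a factor between $A-1$ and $A+1$. Its inverse does the same for the cone $|\xi_2|\leq|\xi_1|$. Statement (2) follows from the cone criterion.
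\end{proof}

The return times are bounded, so the $G$-orbit $\Lambda_1$ of $\Lambda_0$ is a compact hyperbolic set. On it, $G$ is conjugate to the edge shift of a bouquet of $N$ cycles with lengths $L-1,\ldots,L-N$. This subshift is mixing, since $L-1$ and $L-2$ are coprime.

Let $\mu_1$ be the ergodic measure on $\Lambda_1$ obtained from the uniform Bernoulli measure on $\Lambda_0$. Let $\bar\ell$ be the mean return time, and let $\chi$ be the positive exponent of $\mu_1$. Abramov's formula gives $h_{\mu_1}(G)=\log N/\bar\ell$, while $\chi\leq\log(12N)/\bar\ell$. Consequently,
\begin{equation}\label{eqn:ratio}
1-\frac{h_{\mu_1}(G)}{\chi}\leq\frac{\log12}{\log(12N)} .
\end{equation}

\subsection{End of the proof}
Let $D(x,v)=(x,\tau v)$ and $G_N^+=DGD^{-1}$. This map preserves area. The map $D\Phi^\tau D^{-1}$ is the time-one map of the Hamiltonian $u^2/2+\tau^2V(x)$, so it converges to $(x,u)\mapsto(x+u,u)$ as $N\to\infty$.

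Choose $L=L(N)$ so large that $D\kappa D^{-1}$ is $1/N$-close to the identity in $C^N$. Then $G_N^+$ converges to the same shear, with all derivatives on compact sets. Since $\Lambda_1$ lies inside the homoclinic loop, the horseshoe $D\Lambda_1$ lies in $[-w,w]^2$ for large $N$.

Conjugating $G_N^+$ by $(x,u)\mapsto(x,-u)$ gives area-preserving maps $G_N^-$ that converge to $(x,u)\mapsto(x-u,u)$. Let $F_N$ be the product of $n$ maps, where the $i$-th factor is $G^+_N$ or $G^-_N$ according to the sign $e_i$. Statement (1) of Theorem B holds.

A product of mixing subshifts of finite type is again one, so the product of the planar horseshoes is a horseshoe in $W$. It carries the product of the copies of $\mu_1$. Almost every ergodic component of this measure has the single positive exponent $\chi$, with multiplicity $n$. The entropies of the components average to $nh_{\mu_1}(G)$. By (\ref{eqn:ratio}), one of the components, $\mu$, satisfies
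\[
\Delta(\mu)\leq\frac{n\log12}{\log(12N)} .
\]
This is less than $\delta$ once we discard finitely many $N$. Theorem B is proved. \qed

\section{Invariant tori}\label{sec:tori}

In this section we place the horseshoes of Theorem B next to a KAM torus, for a whole box of parameters at once.

We use generating functions. For a function $\sigma(\theta,I')$, let $\Psi[\sigma]$ be the map $(\theta,I)\mapsto(\theta',I')$ defined by
\[
\theta'=\theta+\partial_{I'}\sigma(\theta,I'),\qquad I=I'+\partial_\theta\sigma(\theta,I').
\]
If $\sigma$ is compactly supported and $C^{r+1}$ small, with $r\geq1$, then $\Psi[\sigma]$ is a compactly supported symplectomorphism that is $C^r$ close to the identity. The same holds jointly with parameters.

Conversely, a symplectic map close to the identity on a ball has this form, with small $\sigma$, on any smaller concentric ball. A symplectic map fixing $\mathbb T^n\times\{0\}$ pointwise also has this form near that torus, with $\sigma=O(|I'|^2)$. Indeed, the closed form $(I-I')\,d\theta+(\theta'-\theta)\,dI'$ vanishes along the torus, and is therefore exact near it.

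Fix an open set $U\subset M$ and closed boxes $Q\subset Q'\subset P$, with $Q$ in the relative interior of $Q'$. Fix a smooth function $\lambda:P\to[0,1]$ that equals one on $Q$ and is supported in that interior. Throughout this section we make the following assumption on $(f_a)\in\mathcal F$.
\begin{itemize}
\item[$(*)$] For $a\in Q'$, the map $f_a$ has a KAM torus $\mathcal T_a$ whose orbit lies in $U$. The period $p$ and the vector $\alpha$ do not depend on $a$, and the conjugacy in \textbf{A1} depends smoothly on $a$.
\end{itemize}

For a function $h(I)$ we write $G_h(\theta,I)=(\theta+\nabla h(I),I)$.

\begin{lem}\label{lem:integrable}
After an arbitrarily small perturbation in $\mathcal F$, the following holds for all $a\in Q$. In suitable symplectic coordinates around $\mathcal T_a=\{I=0\}$, we have $f_a^p=G_{h_a}$ on a neighborhood of $\{I=0\}$ that does not depend on $a$. The coordinates and $h_a$ are smooth in $a$, the matrix $D^2h_a(0)$ is invertible, and $\nabla h_a(0)=\alpha$. The orbit of $\mathcal T_a$ is unchanged.
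\end{lem}

\begin{proof}
We first recall the Birkhoff normal form. We claim that for each $m\geq2$ there are symplectic coordinates near $\mathcal T_a$, smooth in $a\in Q'$, in which
\begin{equation}\label{eqn:birkhoff}
f_a^p=G_{h_a}\circ\Psi[\sigma_a],\qquad \sigma_a=O(|I|^m),
\end{equation}
and $h_a$ is a polynomial.

For $m=2$, take the coordinates in \textbf{A2} and $h_a(I)=\alpha\cdot I$. These coordinates can be chosen smoothly in $a$ by the Lagrangian neighborhood theorem.

Suppose that (\ref{eqn:birkhoff}) holds, and let $\sigma_a^{(m)}$ be the part of $\sigma_a$ of degree $m$ in $I$. If $\xi_a$ is homogeneous of degree $m$ in $I$, then conjugation by $\Psi[\xi_a]$ replaces $\sigma_a^{(m)}$ with
\[
\sigma_a^{(m)}(\theta,I)+\xi_a(\theta,I)-\xi_a(\theta+\alpha,I).
\]
Since $\alpha$ is Diophantine, Fourier series give a function $\xi_a$, smooth in all variables, for which this expression equals the average of $\sigma_a^{(m)}$ over $\theta$. Adding that average to $h_a$ gives (\ref{eqn:birkhoff}) for $m+1$. The first step shows that $D^2h_a(0)$ is the invertible matrix in \textbf{A2}.

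Now let $r\geq1$ be given, and take $m=r+2$. Let $\zeta$ be a bump function on $\mathbb R^n$ that equals one near zero, and set
\[
\sigma_{a,\rho}(\theta,I)=\lambda(a)\,\zeta(I/\rho)\,\sigma_a(\theta,I).
\]
The $C^{r+1}$ norm of this function of $(a,\theta,I)$ is $O(\rho)$. Hence the family $f_a\circ\Psi[\sigma_{a,\rho}]^{-1}$ tends to $(f_a)$ in $C^r$ as $\rho\to0$.

For small $\rho$, an orbit starting near $\mathcal T_a$ meets the support of the perturbation only at the first of its next $p$ steps. So the $p$-th iterate of the new map is $f_a^p\circ\Psi[\sigma_{a,\rho}]^{-1}$ there. For $a\in Q$ this equals $G_{h_a}$ near $\{I=0\}$. Finally, $\Psi[\sigma_{a,\rho}]$ fixes the orbit of $\mathcal T_a$ pointwise.
\end{proof}

The function $h_a$ need not be a sum of functions of one variable. Near a single periodic point, however, the variables can be separated exactly.

\begin{lem}\label{lem:shear}
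Let $(f_a)$ be the family given by Lemma \ref{lem:integrable}. There are an integer $\ell\geq1$, a matrix $E$, a ball $W'\subset\mathbb R^{2n}$ centered at zero, and Darboux charts depending smoothly on $a\in Q$, such that:
\begin{enumerate}
\item $f_a^\ell=S_E$ on $W'$;
\item the sets $W',f_a(W'),\ldots,f_a^{\ell-1}(W')$ are disjoint and contained in $U$.
\end{enumerate}
\end{lem}

\begin{proof}
Choose $\beta\in\mathbb Q^n$ close to $\alpha$, and let $q$ be its order in $\mathbb T^n$. By the inverse function theorem and the compactness of $Q$, the equation $\nabla h_a(I_a)=\beta$ has a small solution $I_a$ that is smooth in $a\in Q$. The point $(0,I_a)$ has least period $\ell=pq$ under $f_a$. Its orbit lies in $U$ if $\beta$ is close enough to $\alpha$.

Near this point, $f_a^\ell$ is the time-one map of the Hamiltonian
\[
K_a(I)=q\,\big(h_a(I)-\beta\cdot I\big),
\]
which has a non-degenerate critical point at $I_a$. As $Q$ is contractible, the positive and negative eigenspaces of $D^2K_a(I_a)$ form trivial bundles over $Q$. The Morse lemma with parameters therefore gives local coordinates $u=u_a(I)$, centered at $I_a$ and smooth in $a\in Q$, such that
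\[
K_a=K_a(I_a)+\tfrac12\sum_{i=1}^n e_iu_i^2,\qquad e_i=\pm1 .
\]

Regard $\theta$ near zero as a vector in $\mathbb R^n$, and define $x$ by $\theta=Du_a(I)^{T}x$. Then $x\cdot du=\theta\cdot dI$, so $(x,u)$ is a Darboux chart. In this chart the time-one map of $K_a$ is $S_E$ near the origin. Both statements follow if $W'$ is small enough, uniformly in $a\in Q$.
\end{proof}

\begin{lem}\label{lem:density}
Assume $(*)$ and let $\delta>0$. Arbitrarily close to $(f_a)$ there is a family $(g_a)\in\mathcal F$ such that for every $a\in Q$, the map $g_a$ has a $\delta$-full horseshoe contained in $U$.
\end{lem}

\begin{proof}
Apply Lemmas \ref{lem:integrable} and \ref{lem:shear} with a box $Q''$ in place of $Q$, where $Q$ lies in the relative interior of $Q''$, and $Q''$ in that of $Q'$. We still denote the resulting family by $(f_a)$. Let $\lambda''$ be a cutoff function that equals one on $Q$ and is supported in the relative interior of $Q''$.

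Let $W$ be a smaller ball concentric with $W'$. Take the maps $F_N$ given by Theorem B for $E$, $\delta$ and $W$. For large $N$ we have $S_E^{-1}F_N=\Psi[\sigma_N]$ near $\overline{W'}$, with $\sigma_N\to0$ in $C^\infty$. Let $\zeta$ be supported in $W'$ and equal to one near $\overline W$. Using the charts of Lemma \ref{lem:shear}, define
\[
g_a=f_a\circ\Psi[\lambda''(a)\,\zeta\,\sigma_N].
\]
These families converge to $(f_a)$ in $\mathcal F$ as $N\to\infty$.

For $a\in Q$ and large $N$, Lemma \ref{lem:shear} gives $g_a^\ell=F_N$ on $W$. The $g_a$-orbit of the horseshoe of $F_N$ is thus a horseshoe contained in $U$. Spreading an invariant measure over this orbit divides its entropy and all its exponents by $\ell$. So the quantity (\ref{eqn:defect}) does not change.
\end{proof}

\section{Hausdorff dimension}\label{sec:dim}

We need the following results of Ledrappier and Young \cite{LY} and of Barreira, Pesin and Schmeling \cite{BPS}.

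\begin{thm}\label{thm:LY}
Let $\mu$ be a compactly supported ergodic hyperbolic measure of a $C^2$ diffeomorphism $f$. Let $d^u_\mu$ and $d^s_\mu$ be the dimensions of its conditional measures on unstable and stable manifolds. With the notation of (\ref{eqn:defect}):
\begin{enumerate}
\item there are numbers $d_i\in[0,n_i]$ such that $d^u_\mu=\sum_id_i$ and $h_\mu(f)=\sum_id_i\chi_i$;
\item the pointwise dimension of $\mu$ equals $d^u_\mu+d^s_\mu$ almost everywhere.
\end{enumerate}
\end{thm}

The next lemma passes from entropy and exponents to dimension. Estimates of this kind are used for horseshoes approximating a hyperbolic measure in \cite{Sa} and \cite[Theorem B]{Ze}.

\begin{lem}\label{lem:dimension}
A $\delta$-full horseshoe $\Lambda$ of a symplectic map in dimension $2n$ satisfies $\dim_H\Lambda>2n-2\delta$.
\end{lem}

\begin{proof}
Take an ergodic measure $\mu$ on $\Lambda$ with $\Delta(\mu)<\delta$. The Lyapunov spectrum of a symplectic map is symmetric, so $\sum_in_i=n$. By Statement (1) of Theorem \ref{thm:LY},
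\[
\chi_1(n-d^u_\mu)\leq\sum_i(n_i-d_i)\chi_i=\sum_in_i\chi_i-h_\mu(f)<\delta\chi_1 .
\]
Thus $d^u_\mu>n-\delta$. The map $f^{-1}$ has the same entropy and the same positive exponents, so $d^s_\mu>n-\delta$ as well. Statement (2) and the mass distribution principle finish the proof.
\end{proof}

\begin{lem}\label{lem:open}
Having a $\delta$-full horseshoe contained in a given open set is a $C^1$ open property.
\end{lem}

\begin{proof}
Let $\Lambda$ be such a horseshoe of $f$, with an ergodic measure satisfying $\Delta(\mu)<\delta$. For $g$ close to $f$, structural stability gives a conjugacy $\pi_g:\Lambda\to\Lambda_g$. As $g\to f$, the map $\pi_g$ converges uniformly to the inclusion, and $E^u_g\circ\pi_g$ converges uniformly to $E^u_f$.

The measure $\mu_g=(\pi_g)_*\mu$ is ergodic and has the same entropy as $\mu$. The sum of its positive exponents is $\int\log|\det Dg|_{E^u_g}|\,d\mu_g$, which is continuous in $g$. Its smallest positive exponent is
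\[
\sup_{j\geq1}\ \frac1j\int\log\big\|(Dg^j|_{E^u_g})^{-1}\big\|^{-1}\,d\mu_g ,
\]
which is lower semicontinuous in $g$. Hence $\Delta(\mu_g)<\delta$ for $g$ close to $f$.
\end{proof}

\begin{proof}[Proof of Theorem A]
Fix a countable basis of the topology of $M$ that is closed under finite unions. For $U$ in this basis, let $\mathcal K(U)\subset\mathcal F\times P$ be the set of pairs $((f_b),a)$ such that $f_a$ has a KAM torus whose orbit lies in $U$.

Take a point of $\mathcal K(U)$. By Theorem \ref{thm:KAM}, there are an open set $\mathcal O\subset\mathcal F$ and boxes $Q\subset Q'$ as in Section \ref{sec:tori} with two properties: $\mathcal O\times Q$ is a neighborhood of this point, and every family in $\mathcal O$ satisfies $(*)$. Since $\mathcal F\times P$ is second countable, countably many such sets $\mathcal O_j\times Q_j$ cover $\mathcal K(U)$.

For $m\geq1$, let $\mathcal G(U,j,m)$ be the set of families $(g_a)\in\mathcal O_j$ such that $g_a$ has a $\frac1m$-full horseshoe in $U$ for every $a\in Q_j$. It is open, by Lemma \ref{lem:open} and the compactness of $Q_j$. It is dense in $\mathcal O_j$, by Lemma \ref{lem:density}. Therefore $\mathcal O_j\setminus\mathcal G(U,j,m)$ is nowhere dense in $\mathcal F$. Let $\mathcal R$ be the complement of the union of these sets over all $U$, $j$ and $m$. It is residual.

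Now let $(f_b)\in\mathcal R$ and $a\in P$, and let $\mathcal T$ be a KAM torus of $f_a$. Any neighborhood of the orbit of $\mathcal T$ contains a basis element $U$ that contains this orbit. The pair $((f_b),a)$ belongs to $\mathcal K(U)$, and so to some $\mathcal O_j\times Q_j$. By the definition of $\mathcal R$, the family lies in $\mathcal G(U,j,m)$ for all $m$. By Lemma \ref{lem:dimension}, $U$ contains horseshoes of $f_a$ of dimension greater than $2n-2/m$ for every $m$.

Finally, let $U_0$ be a neighborhood of $\mathcal T$ itself. We apply the above to $U_0\cup\dots\cup f_a^{p-1}(U_0)$. Since $\mathcal S_{f_a}$ is invariant, its intersections with these $p$ sets have the same dimension. Hence $\dim_H(\mathcal S_{f_a}\cap U_0)=2n$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:elliptic}]
By the KAM theorem for elliptic points, every neighborhood of a non-degenerate totally elliptic periodic point contains tori satisfying \textbf{A1} and \textbf{A2}, see \cite{AKN,Bo}. They lie in a ball, so \textbf{A3} holds and Theorem A applies. For a generic symplectomorphism, all totally elliptic periodic points are non-degenerate, by \cite{Ro}.
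\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:flows}]
Fix $\delta>0$. Let $\mathcal G_\delta$ be the set of Hamiltonians for which some Poincar\'e map in some energy level has a $\delta$-full horseshoe. By Lemma \ref{lem:open}, this set is open, and the horseshoe persists for an interval of energies.

The section has dimension $2n-2$. By Lemma \ref{lem:dimension}, and after adding the flow direction, $\mathcal S_H$ meets each of these energy levels in a set of dimension greater than $2n-1-2\delta$. If a set meets a positive measure family of levels of a real Lipschitz function in dimension greater than $d$, then it has dimension at least $d+1$, see \cite[Theorem 7.7]{Ma}. Hence $\dim_H\mathcal S_H\geq2n-2\delta$ for $H\in\mathcal G_\delta$. It remains to show that $\mathcal G_\delta$ is dense.

After a small perturbation, $H$ has a non-degenerate minimum with rationally independent frequencies. Take its Birkhoff normal form of high order at the minimum, and cut off the remainder as in Lemma \ref{lem:integrable}. We may then assume that $H=h(I)$ in action-angle coordinates around some torus $I=I^*$.

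Perturb $h$ near $I^*$ so that $\nabla h(I^*)$ is a positive multiple of a primitive integer vector, and $D^2h(I^*)$ is non-degenerate on $\ker dh(I^*)$. After a unimodular change of coordinates, the integer vector is $(0,\ldots,0,1)$. The level of energy $e=h(I^*)$ is then locally a graph $I_n=-K(I_1,\ldots,I_{n-1})$, where $K$ has a non-degenerate critical point. The Poincar\'e map on the section $\theta_n=0$ in this level is $G_K$. As in Lemma \ref{lem:shear}, it equals $S_E$ in a small Darboux chart.

As in Lemma \ref{lem:density}, composing it with $\Psi[\zeta\sigma_N]$ creates a $\delta$-full horseshoe. The map $\Psi[\zeta\sigma_N]$ is generated, during any fixed short time interval, by a time-dependent Hamiltonian $Y_N(t,z)$. This Hamiltonian is supported in a fixed compact set and tends to zero in $C^\infty$.

Take symplectic flow-box coordinates $(t,H,z)$ just after the section. Replace $H$ by $H+\psi(H)Y_N(t,z)$, where $\psi$ is a cutoff function equal to one near $e$. On the new level of energy $e$ we have $\dot t=1$ in the box, and $z$ follows the flow of $Y_N$. So the new Poincar\'e map is the required composition, and $\mathcal G_\delta$ is dense.

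The set $\bigcap_m\mathcal G_{1/m}$ is residual, and $\dim_H\mathcal S_H=2n$ on it.
\end{proof}

\end{document}
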